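\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tmix}{t_{\textup{mix}}}

\begin{document}

\title{Mixing times for the TASEP with quenched disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{totally asymmetric simple exclusion process, quenched disorder, mixing times, cutoff, coalescence of geodesics, single-step growth}
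\subjclass[2020]{Primary: 60K35; Secondary: 60K37, 60J27}

\begin{abstract}
We consider the totally asymmetric simple exclusion process (TASEP) in which every bond has its own jump rate, either on a segment of size $N$ with open boundaries or on a half-filled ring. For a class of bounded i.i.d.\ rates which includes all uniform distributions bounded away from zero, we show that the mixing time is $N$ times a diverging poly-logarithmic factor. With open boundaries, we also prove cutoff. Thus arbitrarily weak disorder changes the dynamical exponent from $3/2$ to $1$, as predicted in the physics literature. For arbitrary rates bounded away from zero, we prove an upper bound of order $N^3$. This is a special case of a polynomial bound for single-step growth on any bipartite graph. The proofs use the BK inequality to force geodesics to coalesce.
\end{abstract}
\maketitle

\section{Introduction}

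The totally asymmetric simple exclusion process (TASEP) is a standard model for transport in one dimension. Particles hop to the right along a lattice, and jumps onto occupied sites are suppressed. If all bonds have the same rate, the model is exactly solvable and its relaxation is well understood. At maximal current, a system of size $N$ forgets its initial state on the time scale $N^{3/2}$ of the Kardar--Parisi--Zhang (KPZ) universality class \cite{Sch,SS}.

In many applications, such as the motion of ribosomes along messenger RNA, the rates differ from bond to bond. The exact formulas are then lost, and the behavior changes. Tripathy and Barma observed that random rates make the system separate into dense and dilute regions \cite{TB}. Krug argued that these regions grow linearly in time, up to logarithmic corrections \cite{Kru}. This predicts a dynamical exponent $1$ in place of $3/2$. As far as we know, the prediction has remained unproved, and not even a polynomial bound on the mixing time was available.

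In this paper, we prove the prediction for a class of continuous rate distributions. Our starting point is an idea which Schmid used for the homogeneous TASEP with open boundaries \cite{Sch}, building on work of Dey, Joseph and Peled \cite{DJP}. The process has mixed once all geodesics through a strip coalesce. If one path is unusually good, then by rerouting all geodesics are unusually good, and the BK inequality makes it unlikely that two of them are disjoint. In \cite{DJP,Sch}, the necessary estimates come from integrable probability. We give a version of the argument which needs no information about the rates, and combine it with a study of the slowest regions of a random environment.

\subsection{Model and results}

Fix positive rates $r_0,\dots,r_N$. The \textbf{TASEP with open boundaries} is the Markov chain $(\eta_t)_{t\ge0}$ on $\{0,1\}^{\{1,\dots,N\}}$ with the following transitions. For $1\le x<N$, a particle at $x$ jumps to $x+1$ at rate $r_x$ if $x+1$ is empty. A particle enters at an empty site $1$ at rate $r_0$, and a particle at site $N$ leaves at rate $r_N$. For odd $N$, the \textbf{TASEP on the half-filled ring} has $(N+1)/2$ particles on $\Z/(N+1)\Z$, and jumps from $x$ to an empty site $x+1$ occur at rate $r_x$.

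For a Markov chain with stationary distribution $\mu$ and for $\varepsilon\in(0,1)$, the \textbf{mixing time} is
\[
\tmix(\varepsilon):=\inf\Big\{t\ge0\colon \max_{\eta}\big\lVert \P(\eta_t\in\cdot\mid\eta_0=\eta)-\mu\big\rVert_{\textup{TV}}<\varepsilon\Big\}.
\]
For our first two results, the rates are i.i.d.\ under a law $\PP$, and the mixing time is a function of the rates. We assume that the rates take values in $[1,b]$ for some $b>1$, and have a density $f$ such that
\begin{equation}\label{eq:density}
c(r-1)^\kappa\le f(r)\le C(r-1)^\kappa\qquad\text{for all }r\in(1,b)
\end{equation}
and some constants $\kappa\ge0$ and $c,C>0$. The lower endpoint $1$ only fixes the unit of time.

\begin{theorem}\label{thm:order}
Assume \eqref{eq:density}, and consider the TASEP with open boundaries or on the half-filled ring. There is a constant $C_1$, depending only on $f$, such that for all $\varepsilon\in(0,\frac12)$,
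\[
\lim_{N\to\infty}\PP\left(\frac{N\log^2N}{(\log\log N)^{14}}\le \tmix(\varepsilon)\le N\log^{C_1}N\right)=1 .
\]
\end{theorem}

Here $b$ may be arbitrarily close to $1$. Since the mixing time for constant rates is at least of order $N^{3/2}$, weak disorder speeds up mixing by a polynomial factor. With open boundaries, the convergence to equilibrium is abrupt.

\begin{theorem}\label{thm:cutoff}
Assume \eqref{eq:density}, and consider the TASEP with open boundaries. There are times $T_N$, depending on the rates, and a constant $C_2$, depending only on $f$, such that for all $\varepsilon\in(0,1)$,
\[
\lim_{N\to\infty}\PP\left(|\tmix(\varepsilon)-T_N|\le\sqrt N\log^{C_2}N\right)=1 .
\]
In particular, \textbf{cutoff} occurs: $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ in probability.
\end{theorem}

The time $T_N$ is given in \eqref{eq:T}. Both theorems rely on a bound which holds for all rates, and which does not require a one-dimensional geometry. Let $G$ be a finite connected bipartite graph whose vertex set $V$ has at least two elements. A \textbf{height function} is a map $h\colon V\to\Z$ with $|h(x)-h(y)|=1$ for all neighbors $x\sim y$. In the \textbf{single-step model} with rates $(r_x)_{x\in V}$, a local minimum at $x$ is raised by $2$ at rate $r_x$. We view this as a Markov chain on height functions modulo additive constants.

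\begin{theorem}\label{thm:general}
There is a universal constant $C_3$ with the following property. If $G$ has diameter $d$ and maximal degree $\mathfrak d$, and if the smallest rate is $r_{\min}>0$, then the single-step model has a unique stationary distribution, and for all $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)\le C_3\log(2/\varepsilon)\,\frac{|V|\,d^2\log^2(2\mathfrak d)}{r_{\min}} .
\]
\end{theorem}

Let $G_N$ be the segment or the cycle with vertices $0,\dots,N$. Under the substitution
\begin{equation}\label{eq:height}
h(x)-h(x-1)=1-2\eta(x),
\end{equation}
the single-step model on $G_N$ is the TASEP with open boundaries or on the half-filled ring, respectively. Both therefore mix in time $O(N^3/r_{\min})$ for every choice of the rates. On the torus $(\Z/n\Z)^k$ with even $n$ and unit rates, we obtain the bound $O(n^{k+2})$ for the totally asymmetric hypercube stacking model \cite{FT}, a standard model for KPZ growth in higher dimensions.

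\subsection{Related work}

Mixing times for asymmetric exclusion processes with open boundaries and constant bulk rates were studied by Gantert, Nestoridi and Schmid \cite{GNS}. For the TASEP, the order $N^{3/2}$ in the maximal current phase was found in \cite{Sch}, up to a logarithmic factor. Elboim and Schmid proved cutoff at a linear time in the high and low density phases, and the order $N^2$ on the coexistence line \cite{ES}. Schmid and Sly determined the order of the mixing time on the ring and showed that there is no cutoff \cite{SS}. The scaling limit on the ring at the relaxation scale was recently constructed in \cite{ACS}. All of these works use homogeneous bulk rates.

In a random environment, mixing times were studied for partially asymmetric dynamics on a closed segment \cite{Sch19,LY}. That chain is reversible, and it is governed by traps in a random potential. For symmetric dynamics with reservoirs on general graphs, see \cite{SchSin}.

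For the TASEP with random rates, Sepp\"al\"ainen established a hydrodynamic limit \cite{Sep}. Phase separation corresponds to a flat piece in its flux function. Such a piece was shown to exist by Bahadoran and Bodineau for dilute disorder \cite{BB}, and by Sly for general disorder \cite{Sly}. These results concern times of order $N$. By Theorem~\ref{thm:order}, mixing takes longer, and it depends on differences of currents which vanish in the hydrodynamic limit. We refer to \cite{Kru,QS,TB} for heuristics and simulations.

Besides the coalescence argument of \cite{DJP,Sch}, we borrow several tools. The path representation in Section~\ref{sec:growth} is a form of the variational coupling of \cite{Sep}. We bound fluctuations from below by a small change of measure, in the manner of \cite{Cha}. The comparison of environments by adding independent weights follows \cite{Sly}. Our treatment of the slowest regions is modeled on Lifshitz tails and Wegner estimates for random Schr\"odinger operators \cite{Kon,Weg}.

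\subsection{Intuition for the almost linear mixing time}

A stretch of $k$ bonds of rate $1$ carries a current of about $\frac14+\frac3{8k}$, and faster bonds carry more. Among $N$ random bonds, the longest stretches with rates very close to $1$ have length $k=\log^{1+o(1)}N$. They act as bottlenecks. The two narrowest bottlenecks are at a distance of order $N$, and their currents should differ by $k^{-2+o(1)}$. The region between them must be filled or emptied at this small net rate, which takes time $N\log^{2+o(1)}N$.

In terms of geodesics, this is the time after which it pays to travel to the narrowest bottleneck. From then on, all geodesics run through a strip of poly-logarithmic width, where they still have to coalesce. The rates in this strip are highly atypical, and a bound on the coalescence time which is exponential in the width would not suffice. This is why we need Theorem~\ref{thm:general}.

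\subsection{Outline of the paper}

In Section~\ref{sec:growth}, we express the single-step model through paths which avoid the rings of its clocks. Theorem~\ref{thm:general} is proved in Section~\ref{sec:general}. In Section~\ref{sec:upper}, we state the properties of the random environment that we need, and deduce the upper bound in Theorem~\ref{thm:order} and the estimate in Theorem~\ref{thm:cutoff}. These properties are established in Section~\ref{sec:env}, using last passage percolation. Section~\ref{sec:lower} contains the lower bound in Theorem~\ref{thm:order}.

\subsection{Open questions}

We do not determine the power of the logarithm in Theorem~\ref{thm:order}, and \eqref{eq:density} excludes rates which take only two values.

\begin{conjecture}
Under \eqref{eq:density}, and also for non-degenerate two-valued rates, the mixing time is $N\log^{2+o(1)}N$ in probability.
\end{conjecture}

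By \cite{ES} and Theorem~\ref{thm:general}, the largest mixing time over all rates bounded below by $1$ lies between the orders $N^2$ and $N^3$.

\begin{question}
What is the order of this worst-case mixing time for the TASEP with open boundaries?
\end{question}

\section{The TASEP as a growth model}\label{sec:growth}

Throughout, $c$ and $C$ are positive constants whose values may change from line to line. They are universal in Section~\ref{sec:general}, and may depend on $f$ elsewhere. We write $\P$ and $\E$ for probabilities and expectations with the rates held fixed.

\subsection{Canonical coupling and geodesics}

Let $\rho$ be the graph distance on $G$. Attach to each vertex $x$ an independent Poisson clock of rate $r_x$. When it rings, we perform the update
\begin{equation}\label{eq:update}
h(x)\longmapsto 1+\min_{y\sim x}h(y).
\end{equation}
On height functions, this is the single-step model. Using the same clocks for all initial states gives the \textbf{canonical coupling}.

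Almost surely, no two clocks ring together and no clock rings at a given deterministic time. In the following definitions, we only allow times at which no clock rings. A \textbf{path} from $(x,s)$ to $(y,t)$ consists of a nearest neighbor walk $x=x_0,\dots,x_k=y$ and times $s=s_0\le\dots\le s_{k+1}=t$ such that the clock at $x_i$ does not ring during $[s_i,s_{i+1}]$. We say that the path is at $x_i$ during $[s_i,s_{i+1}]$, and we call $k$ its \textbf{cost}. Let $D_{s,t}(x,y)$ be the minimal cost of such a path. Minimizers are called \textbf{geodesics}. Two paths \textbf{meet} if they are at the same vertex at the same time. In that case we can exchange their continuations without changing the total cost.

For $s\le u\le t$, the definition gives
\begin{gather}
D_{s,t}(x,y)=\min_z\big(D_{s,u}(x,z)+D_{u,t}(z,y)\big),\label{eq:compose}\\
|D_{s,t}(x,y)-D_{s,t}(x',y')|\le\rho(x,x')+\rho(y,y').\label{eq:lip}
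\end{gather}
A path can wait at $x$, step aside and return at each ring, and walk to $y$ at the end. Hence
\begin{equation}\label{eq:wait}
0\le D_{s,t}(x,y)-\rho(x,y)\le2\,\#\{\text{rings at $x$ during }[s,t]\}.
\end{equation}
These three relations show that $D_{s,t}(x,y)$ is non-decreasing in the interval $[s,t]$.

\begin{lemma}\label{lem:variational}
Let $h_0\colon V\to\Z$ be $1$-Lipschitz, and let $(h_t)$ evolve by \eqref{eq:update}. Then
\[
h_t(y)=\min_x\big(h_0(x)+D_{0,t}(x,y)\big).
\]
In particular, the height function $h_0=\rho(o,\cdot)$ evolves into $h_t=D_{0,t}(o,\cdot)$ for every $o\in V$.
\end{lemma}

\begin{proof}
The right-hand side is $1$-Lipschitz, so by \eqref{eq:compose} it suffices to treat a time interval with at most one ring. Without a ring, $D_{0,t}=\rho$ and the claim is clear. With a single ring at $z$, we have $D_{0,t}(x,y)=\min_{w\ne z}(\rho(x,w)+\rho(w,y))$. The right-hand side is then $\min_{w\ne z}(h_0(w)+\rho(w,y))$. This equals $h_0(y)$ for $y\neq z$, and $1+\min_{w\sim z}h_0(w)$ for $y=z$. The last claim follows from \eqref{eq:lip}.
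\end{proof}

Let $\cC_{s,t}$ be the \textbf{coalescence event} that
\begin{equation}\label{eq:coal}
D_{s,t}(x,y)+D_{s,t}(x',y')=D_{s,t}(x,y')+D_{s,t}(x',y)\quad\text{for all }x,x',y,y'\in V.
\end{equation}
Equivalently, $D_{s,t}(x,y)$ is the sum of a function of $x$ and a function of $y$. By \eqref{eq:compose}, this property passes from a time interval to any larger one. By Lemma~\ref{lem:variational}, on $\cC_{0,t}$ all copies of the chain agree at time $t$, modulo additive constants. This criterion replaces the competition interface of \cite{Sch}, whose construction shifts the sites and so relies on constant bulk rates.

\subsection{Current and concentration}

Fix a stationary distribution. Since height differences are bounded, all vertices are raised at the same average rate $J(G)$, which we call the \textbf{current}. We set $e(x,y;t):=\E[D_{0,t}(x,y)]$. For a connected subgraph $I$ with at least two vertices, we define $D^I$, $e_I$, $\cC^I$ and $J(I)$ by allowing only paths in $I$, with the same clocks.

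\begin{lemma}\label{lem:means}
For all $x,y\in V$ and $t,u\ge0$, we have $e(x,y;t)=e(y,x;t)$ and
\begin{gather}
e(x,x;2t)\le2e(x,y;t),\qquad 0\le e(x,y;t+u)-e(x,y;t)\le2u\max_zr_z,\label{eq:reflect}\\
2J(G)t\le e(x,y;t)\le2J(G)t+2|V|.\label{eq:means}
\end{gather}
In particular, $J(G)$ does not depend on the stationary distribution, and $J(I)\ge J(G)$.
\end{lemma}

\begin{proof}
The symmetry holds because the clocks are invariant under time reversal. Then \eqref{eq:reflect} follows from \eqref{eq:compose}--\eqref{eq:wait}. For a stationary process, $\E[h_t(y)-h_0(y)]=2J(G)t$. By Lemma~\ref{lem:variational} and \eqref{eq:lip},
\[
D_{0,t}(x,y)-2|V|\le h_t(y)-h_0(y)\le D_{0,t}(y,y).
\]
This gives the upper bound in \eqref{eq:means}, and the lower bound for $x=y$. The first inequality in \eqref{eq:reflect} extends the lower bound to all $x,y$. Finally, $D^I\ge D$.
\end{proof}

An \textbf{interval} is a connected subgraph of $G_N$ with at least two vertices which is not a cycle. We write $|I|$ for its number of vertices. Set $J_N:=J(G_N)$ and
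\[
\chi(t):=\sqrt{t+1}\,\log^2N .
\]
Let $\cG$ be the event that
\begin{equation}\label{eq:good}
|D^I_{s,t}(x,y)-e_I(x,y;t-s)|\le\chi(t-s)
\end{equation}
holds whenever $I$ is an interval or $G_N$, $x,y\in I$, and $0\le s\le t\le N^2$.

\begin{lemma}\label{lem:conc}
We have $\P(\cG)\to1$ as $N\to\infty$, uniformly over all rates in $[1,b]$.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be the event that no clock rings more than $\log N$ times in any of the time intervals $[j,j+1]$ with $j\in\{0,\dots,N^2\}$. Its complement has a super-polynomially small probability. By \eqref{eq:wait} and the Cauchy--Schwarz inequality, conditioning on $\Omega_0$ changes the mean of $D^I_{s,t}(x,y)$ by at most $1$.

Let $s<t$ be integers. Given $\Omega_0$, the clocks in different unit time intervals are independent. By \eqref{eq:compose} and \eqref{eq:wait}, resampling one such interval changes $D^I_{s,t}(x,y)$ by at most $2\log N$. By the bounded differences inequality \cite{McD}, a deviation of $\frac12\sqrt{t-s}\log^2N$ from the conditional mean has probability at most $2\exp(-\frac18\log^2N)$. A union bound covers all $I,x,y$ and all integer times. For general times with $t-s\ge2$, we compare with $[\lceil s\rceil,\lfloor t\rfloor]$ and $[\lfloor s\rfloor,\lceil t\rceil]$, and use \eqref{eq:reflect}. For $t-s<2$, the bound \eqref{eq:good} follows on $\Omega_0$ from \eqref{eq:wait}.
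\end{proof}

\subsection{Second class particles}

Consider open boundaries, and let $\eta_t^{\mathbf0}$ and $\eta_t^{\mathbf1}$ start from the empty and the full configuration. The canonical coupling preserves the component-wise order, so every other copy lies between these two. Writing $|\eta|$ for the number of particles, $S_t:=|\eta^{\mathbf1}_t|-|\eta^{\mathbf0}_t|\ge0$ is the number of \textbf{second class particles}, and all copies agree when $S_t=0$. The two initial height functions are $\rho(0,\cdot)$ and $\rho(N,\cdot)$. Thus \eqref{eq:height} and Lemma~\ref{lem:variational} give
\begin{equation}\label{eq:mass}
\begin{split}
2|\eta_t^{\mathbf0}|&=N+D_{0,t}(0,0)-D_{0,t}(0,N),\\
2|\eta_t^{\mathbf1}|&=N+D_{0,t}(N,0)-D_{0,t}(N,N).
\end{split}
\end{equation}
We define the boundary currents
\[
j_0(t):=r_0\P(\eta_t^{\mathbf0}(1)=0)\qquad\text{and}\qquad j_N(t):=r_N\P(\eta_t^{\mathbf1}(N)=1).
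\]

\begin{lemma}\label{lem:boundary}
The functions $j_0$ and $j_N$ are non-increasing and at least $J_N$. They are the derivatives of $\frac12e(0,0;\cdot)$ and $\frac12e(N,N;\cdot)$, respectively, and
\[
\frac{d}{dt}\E[S_t]\le-(j_0(t)-J_N)-(j_N(t)-J_N).
\]
\end{lemma}

\begin{proof}
By order preservation and the Markov property, the law of $\eta_t^{\mathbf0}$ increases stochastically in $t$ and stays below the stationary distribution. The reverse holds for $\eta_t^{\mathbf1}$. This proves the first claim. It also shows that the expected exit rate of $\eta^{\mathbf0}_t$ and the expected entrance rate of $\eta^{\mathbf1}_t$ are at most $J_N$, which gives the displayed inequality. Finally, $\frac12D_{0,t}(0,0)$ counts the particles that have entered $\eta^{\mathbf0}$, and $\frac12D_{0,t}(N,N)$ counts those that have left $\eta^{\mathbf1}$.
\end{proof}

\section{Mixing times for arbitrary rates}\label{sec:general}

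Theorem~\ref{thm:general} follows from the next proposition and the coupling inequality.

\begin{proposition}\label{pro:coal}
In the setting of Theorem~\ref{thm:general}, there is some $\tau\le C|V|d^2\log^2(2\mathfrak d)/r_{\min}$ such that $\P(\cC_{0,t})\ge1-(7/8)^{\lfloor t/\tau\rfloor}$ for all $t\ge0$.
\end{proposition}

By \eqref{eq:lip}, the costs of all geodesics over a given time interval differ by at most $2d$. We will show that after time $\tau$, these costs fluctuate by more than this amount. The BK inequality then forces the geodesics to meet with positive probability. We write
\[
Y_{s,t}:=\min_{x,y}D_{s,t}(x,y)\qquad\text{and}\qquad X_t:=D_{0,t}(o,o),
\]
where $o$ is a vertex with $r_o=r_{\min}$. The proof uses three lemmas.

\begin{lemma}\label{lem:BK}
The probability that there are two paths over $[0,t]$ which both have cost at most $k$ and do not meet is at most $\P(Y_{0,t}\le k)^2$.
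\end{lemma}

\begin{proof}
Divide $[0,t]$ into $n$ equal slabs. Call the cell $(x,j)$ open if the clock at $x$ does not ring in slab $j$. Let $B$ be the event that there are open cells $(x_1,1),\dots,(x_n,n)$ with $\sum_j\rho(x_j,x_{j+1})\le k$. Then $B$ is an increasing event of independent Bernoulli variables, and it almost surely implies $Y_{0,t}\le k$. The BK inequality \cite{BK} states that $B$ occurs on two disjoint sets of cells with probability at most $\P(B)^2$.

Suppose that two paths as in the statement exist, and that no slab contains two rings. In each slab, record the positions of both paths at a common time, which we take to be the time of the ring if there is one. The recorded cells are open and distinct, so $B$ occurs on two disjoint sets of cells. The probability that some slab contains two rings vanishes as $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:advance}
For $u:=24d\log(2\mathfrak d)/r_{\min}$, we have $\P(Y_{0,u}\le4d)\le\frac1{20}$.
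\end{lemma}

\begin{proof}
Take $h_0\equiv0$ in Lemma~\ref{lem:variational}, so that $Y_{0,u}=\min_yh_u(y)$. By \eqref{eq:update}, we can compute $h_u(y)$ by going backwards in time from $(y,u)$, moving to a lowest neighbor at each ring of the current vertex, and counting the moves. Set $k:=4d+1$, and extend the clocks to negative times. For a fixed walk $y_1,\dots,y_k$, the successive backward waiting times for a ring at $y_1,\dots,y_k$ are independent exponential variables with rates at least $r_{\min}$. If $Y_{0,u}<k$, then their sum exceeds $u$ for some walk. A Chernoff bound and $|V|\le(2\mathfrak d)^d$ give
\[
\P(Y_{0,u}<k)\le|V|\,\mathfrak d^{k}\,2^ke^{-r_{\min}u/2}\le(2\mathfrak d)^{-6d}\le\tfrac1{20}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tilt}
For all $t,u>0$, the total variation distance between the laws of $X_t$ and $X_{t+u}$ is at most $\frac u2\sqrt{|V|r_{\min}/t}$.
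\end{lemma}

\begin{proof}
Let $P$ be the law of $(h_s)_{s\le t}$ started from $h_0=\rho(o,\cdot)$. Let $P'$ be its law when all rates are multiplied by $1+\delta$, where $\delta:=u/t$. Then $h_t(o)$ is distributed as $X_t$ under $P$, and as $X_{t+u}$ under $P'$. If $R$ is the number of jumps of the chain and $q(h)$ is its total jump rate under $P$, then
\[
\frac{dP}{dP'}=(1+\delta)^{-R}\exp\Big(\delta\int_0^tq(h_s)\,ds\Big).
\]
Under $P$, the integral has the same mean as $R$. So the relative entropy of $P$ with respect to $P'$ equals $\E[R](\delta-\log(1+\delta))\le\frac12\delta^2\E[R]$. Since $h_t(x)-h_0(x)\le h_t(o)$, no vertex is raised more often than $o$. Hence $\E[R]\le|V|r_{\min}t$, and Pinsker's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:coal}]
Take $u$ from Lemma~\ref{lem:advance}, and set $t:=100u^2|V|r_{\min}$ and $\tau:=t+u$. Let $k$ be a median of $X_t$. Lemma~\ref{lem:tilt} gives $\P(X_\tau\le k)\ge\frac9{20}$. On the other hand, $Y_{0,\tau}\ge X_t-2d+Y_{t,\tau}$ by \eqref{eq:compose} and \eqref{eq:lip}. Therefore
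\[
\P(Y_{0,\tau}\le k+2d)\le\P(X_t<k)+\P(Y_{t,\tau}\le4d)\le\tfrac{11}{20}.
\]
Suppose that $\cC_{0,\tau}$ fails. Then for some $x,x',y,y'$, the left-hand side of \eqref{eq:coal} is strictly smaller than the right-hand side. Geodesics from $x$ to $y$ and from $x'$ to $y'$ cannot meet, since exchanging their continuations would give the opposite inequality. If in addition $X_\tau\le k$, both have cost at most $k+2d$. By Lemma~\ref{lem:BK},
\[
\P(\cC_{0,\tau})\ge\tfrac9{20}-\big(\tfrac{11}{20}\big)^2>\tfrac18 .
\]
The events $\cC_{j\tau,(j+1)\tau}$ are independent, and each of them implies coalescence on every larger time interval. This completes the proof.
\end{proof}

\section{Mixing times for random rates}\label{sec:upper}

From now on, we assume \eqref{eq:density}, take $N$ large, and abbreviate
\[
\theta:=\log\log N .
\]
The following proposition collects what we need to know about the rates. Its proof is deferred to Section~\ref{sec:env}.

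\begin{proposition}\label{pro:env}
There are a constant $C_0$ and integers $\ell=\ell(N)\in[\log^{20}N,\log^{C_0}N]$ such that, with $\Delta:=\log^{-C_0}N$, the following statements hold with $\PP$-probability tending to one.
\begin{enumerate}
\item[(a)] There are $0<p<q<N$ with $q-p\le\Delta^{-1}$ such that $J(K)\ge J([p,q])+\Delta$ for every interval $K$ without a vertex in $(p,q)$.
\item[(b)] We have $J_N\le\frac13$. There are intervals $W_1\subseteq[\frac N5,\frac{2N}5]$ and $W_2\subseteq[\frac{3N}5,\frac{4N}5]$ with $|W_i|\le\Delta^{-1}$ and $J(W_i)\le J_N+\theta^5\log^{-2}N$.
\item[(c)] Each of $[0,\frac N5)$ and $(\frac{2N}5,\frac{3N}5)$ contains at least $N/(10\ell)$ disjoint intervals $B$ with $|B|=\ell$ and $J(B)\ge J_N+\theta^{-8}$.
\end{enumerate}
\end{proposition}

We call $[p,q]$ the \textbf{bottleneck}. In this section, we fix rates in $[1,b]$ which satisfy (a). All estimates are uniform over such rates.

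\subsection{Coalescence of geodesics in the bottleneck}

\begin{lemma}\label{lem:trap}
Let $\bar I$ be the interval of all vertices within distance $\Delta^{-2}\log^6N$ of $[p,q]$. On $\cG$, every geodesic within the time interval $[0,N^2]$ has the following properties.
\begin{enumerate}
\item[(i)] It visits $[p,q]$ in every stretch of duration $2N/\Delta$.
\item[(ii)] It stays in $\bar I$ between any two visits to $[p,q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a piece of a geodesic which has duration $t$ and avoids $(p,q)$. It stays in an interval $K$ as in (a). By \eqref{eq:means} and \eqref{eq:good}, its cost is at least $2(J([p,q])+\Delta)t-\chi(t)$. The piece is itself a geodesic, so its cost is at most $2J_Nt+2(N+1)+\chi(t)$. Since $J_N\le J([p,q])$, we get $\Delta t\le N+1+\chi(t)$. This fails for $t=2N/\Delta$, which proves (i).

If both endpoints of the piece are in $\{p,q\}$, we compare it with a path inside $[p,q]$. Its cost is then at most $2J([p,q])t+2(\Delta^{-1}+1)+\chi(t)$. Hence $\Delta t\le\Delta^{-1}+1+\chi(t)$, which forces $t\le\Delta^{-2}\log^5N$. As $J([p,q])\le b$, the piece makes at most $\Delta^{-2}\log^6N$ steps. This proves (ii).
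\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:order}]
Set $s:=2N/\Delta$, $s':=3N/\Delta$ and $t:=5N/\Delta$. On $\cG$, Lemma~\ref{lem:trap} shows that all geodesics over $[0,t]$ stay in $\bar I$ during $[s,s']$. Thus for all $x$ and $y$,
\[
D_{0,t}(x,y)=\min_{z,z'\in\bar I}\big(D_{0,s}(x,z)+D^{\bar I}_{s,s'}(z,z')+D_{s',t}(z',y)\big).
\]
It follows that $\cG\cap\cC^{\bar I}_{s,s'}\subseteq\cC_{0,t}$. Since $|\bar I|^3=o(s'-s)$, Lemma~\ref{lem:conc} and Proposition~\ref{pro:coal} give $\P(\cC_{0,t})\to1$. Hence $\tmix(\varepsilon)\le5N/\Delta$ for large $N$.
\end{proof}

\subsection{Cutoff for open boundaries}

Recall the boundary currents from Lemma~\ref{lem:boundary}, and define
\begin{equation}\label{eq:T}
T=T_N:=\inf\big\{t\ge0\colon\max(j_0(t),j_N(t))\le J_N+\Delta/2\big\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
By Lemma~\ref{lem:boundary},
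\begin{equation}\label{eq:drain}
\frac d{dt}\E[S_t]\le-\frac\Delta2\qquad\text{for }t<T.
\end{equation}
Since $S_0=N$, this gives $T\le2N/\Delta$. Set $\chi_*:=\chi(3N/\Delta)$ and $w:=100\chi_*/\Delta$, and note that $T+w\le3N/\Delta$. We show that $|\tmix(\varepsilon)-T|\le w$ for large $N$.

For the upper bound, let $t:=T+w$, $s:=t/2-\chi_*/b$ and $s':=t/2+\chi_*/b$. Write $a(u):=e(0,0;u)$ and $a_p(u):=e_{[0,p]}(0,0;u)$. We have $a_p\ge a$, and $a'\le2J_N+\Delta$ on $[T,\infty)$. Lemma~\ref{lem:boundary}, applied to $[0,p]$, gives $a_p'\ge2J([0,p])\ge2J_N+2\Delta$. Consequently,
\[
a_p(t)\ge a(t)+100\chi_* .
\]
Assume that $\cG$ holds, and let $\gamma$ be a geodesic from $(0,0)$ to $(0,t)$. Suppose that $\gamma$ stays in $[0,p]$ until time $s$, when it is at a vertex $z$. By \eqref{eq:good} and \eqref{eq:reflect}, its cost is at least
\begin{align*}
e_{[0,p]}(0,z;s)+e(z,0;t-s)-2\chi_*&\ge\tfrac12a_p(2s)+\tfrac12a(2t-2s)-2\chi_*\\
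&\ge\tfrac12(a_p(t)-4\chi_*)+\tfrac12a(t)-2\chi_*\\
&\ge a(t)+46\chi_* .
\end{align*}
This contradicts \eqref{eq:good}. So $\gamma$ visits $p$ by time $s$. By the same argument, it visits $p$ after time $s'$. Lemma~\ref{lem:trap}(ii) shows that $\gamma$ stays in $\bar I$ during $[s,s']$. Using $[q,N]$ and $j_N$, we get the same conclusion for a geodesic from $(N,0)$ to $(N,t)$.

On $\cC^{\bar I}_{s,s'}$, the identity \eqref{eq:coal} lets us reconnect these two geodesics crosswise during $[s,s']$ without increasing the total cost. Hence
\[
D_{0,t}(0,N)+D_{0,t}(N,0)\le D_{0,t}(0,0)+D_{0,t}(N,N),
\]
and $S_t=0$ by \eqref{eq:mass}. Since $s'-s\ge\sqrt N$, Lemma~\ref{lem:conc} and Proposition~\ref{pro:coal} give $\P(S_t=0)\to1$. Thus $\tmix(\varepsilon)\le T+w$.

For the lower bound, we may assume $T\ge w$. By \eqref{eq:mass}, on $\cG$ the numbers $|\eta^{\mathbf0}_u|$ and $|\eta^{\mathbf1}_u|$ are within $\chi_*$ of their means for all $u\le T+w$. The law of $\eta^{\mathbf0}_{T+w}$ is within $o(1)$ of the stationary distribution $\mu$. So with $\mu$-probability $1-o(1)$, the number of particles is within $\chi_*$ of $\bar n:=\E[|\eta^{\mathbf0}_{T+w}|]$. By \eqref{eq:drain}, we have $\E[S_{T-w}]\ge50\chi_*$. Hence the mean of $|\eta^{\mathbf0}_{T-w}|$ or of $|\eta^{\mathbf1}_{T-w}|$ differs from $\bar n$ by at least $25\chi_*$. The corresponding law is at total variation distance $1-o(1)$ from $\mu$, and so $\tmix(\varepsilon)\ge T-w$.

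Finally, the lower bound in Theorem~\ref{thm:order}, which we prove in Section~\ref{sec:lower}, gives $w=o(T)$. This yields cutoff.
\end{proof}

\section{Bottlenecks in a random environment}\label{sec:env}

In this section, we prove Proposition~\ref{pro:env}. We first show that the current of a long interval is almost the smallest current of its short subintervals. We then bound the spacing of the smallest such currents from both sides.

\subsection{Currents via last passage percolation}

Let $I$ be an interval or $G_N$, and let $(\omega_{x,j})_{x\in I,j\in\Z}$ be independent exponential variables of mean $1$. Given numbers $m_x\ge0$, a nearest neighbor walk $(x_0,\dots,x_k)$ in $I$ started at level $j$ has the \textbf{weight} $\sum_{i=1}^km_{x_i}\omega_{x_i,j+i}$. Let $\cL_n$ be the maximal weight of a walk with $n$ steps started at level $0$. By subadditivity, we can define
\[
\lambda(I)=\lambda(I,m):=\lim_{n\to\infty}\frac{\E[\cL_n]}n=\inf_n\frac{\E[\cL_n]}n .
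\]
This is increasing in $I$. As a function of $m$, it is increasing, convex and homogeneous of degree one.

Unless stated otherwise, we take $m_x:=1/r_x$ and write $u_x:=1-m_x$. In the single-step model, the height at $x$ reaches $j$ an exponential time of mean $m_x$ after all its neighbors have reached $j-1$. These hitting times therefore satisfy the last passage recursion, which is Rost's correspondence \cite{Ros}. As heights grow at speed $2J(I)$, we obtain
\begin{equation}\label{eq:lambdaJ}
\lambda(I)=\frac1{2J(I)} .
\end{equation}
The TASEP with open boundaries, $n$ sites and all rates equal to $1$ has current $(n+2)/(4n+2)$; see \cite{DEHP}. Thus for every interval $I$ and $m\le1$,
\begin{equation}\label{eq:catalan}
\lambda(I,m)\le\lambda(I,1)=2-\frac3{|I|+1}.
\end{equation}

In the next two lemmas, we assume that $m\le1$ and $n\ge|I|$. We let $\Gamma$ be a maximizing walk for $\cL_n$, chosen by a fixed rule, and set $\pi_x:=\frac1n\E[\#\{1\le i\le n\colon\Gamma_i=x\}]$.

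\begin{lemma}\label{lem:cut}
Cut $\Gamma$ by any measurable rule into $Q$ consecutive pieces, where the $i$-th piece has $k_i$ steps and stays in an interval $I_i\subseteq I$. Then
\[
\lambda(I)\le\frac{\E[\cL_n]}n\le\frac1n\E\Big[\sum_{i=1}^Qk_i\lambda(I_i)\Big]+C\log n\sqrt{\frac{\E[Q]}n} .
\]
\end{lemma}

\begin{proof}
Fix an interval $I'\subseteq I$, a starting level and $k\ge1$. Let $M(x,y)$ be the maximal weight of a walk in $I'$ from $x$ to $y$ with $k$ steps, provided that such a walk exists. Reversing the walks gives $|\E[M(x,y)]-\E[M(y,x)]|\le1$. Going back and forth between $x$ and $y$ many times gives $\E[M(x,y)]+\E[M(y,x)]\le2k\lambda(I')$. Thus $\E[M(x,y)]\le k\lambda(I')+1$.

A function of independent standard exponential variables which is $1$-Lipschitz in the Euclidean norm exceeds its mean by $z$ with probability at most $Ce^{-cz}$, for universal constants. This is a standard consequence of the Poincar\'e inequality; see \cite{BL}. It applies to $M(x,y)/\sqrt k$. Let $Z$ be the maximum of $(M(x,y)-k\lambda(I'))_+/\sqrt k$ over all $I',x,y$, all $k\le n$ and all starting levels in $[0,n]$. There are $O(n^6)$ choices, so $\E[Z^2]\le C\log^2n$. Now
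\[
\cL_n\le\sum_{i=1}^Q\big(k_i\lambda(I_i)+Z\sqrt{k_i}\big)\le\sum_{i=1}^Qk_i\lambda(I_i)+Z\sqrt{Qn},
\]
and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:sprinkle}
Let $I$ be an interval and $0<m\le m'\le1$. If $n$ exceeds a universal constant, then
\[
\lambda(I,m')\ge\lambda(I,m)+\sum_{x\in I}(m'_x-m_x)\pi_x-n^{-1/3}.
\]
\end{lemma}

\begin{proof}
An exponential variable of mean $m'_x$ is the sum of an exponential variable of mean $m_x$ and an independent variable. The latter is zero with probability $m_x/m'_x$, and exponential of mean $m'_x$ otherwise. Construct the weights for $m'$ in this way, and evaluate them along $\Gamma$. This shows that the maximal weight $\cL_n'$ for $m'$ satisfies
\[
\E[\cL'_n]\ge\E[\cL_n]+n\sum_x(m'_x-m_x)\pi_x .
\]
We have $\E[\cL_n]\ge n\lambda(I,m)$. Lemma~\ref{lem:cut} with a single piece gives $\E[\cL_n']\le n\lambda(I,m')+C\sqrt n\log n$.
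\end{proof}

\subsection{Reduction to short intervals}

We fix the parameters
\begin{gather*}
A:=200(1+\kappa),\qquad \ell:=\lceil\log^{2A+20}N\rceil,\qquad L:=\ell\lceil\log N\rceil,\\
\delta_0:=\theta^{-7},\qquad \zeta:=\ell^{-1}\log^3N,\qquad n_0:=\lceil\exp(\theta^2)\rceil .
\end{gather*}
Note that $n_0$ exceeds every power of $\log N$. A \textbf{block} is an interval of the form $[j\ell,(j+1)\ell-1]\subseteq[0,N]$ with $j\in\Z$. We call a block $B$ \textbf{fast} if $\lambda(B)\le2-\delta_0$.

\begin{lemma}\label{lem:fast}
A given block is fast with $\PP$-probability tending to one.
\end{lemma}

\begin{proof}
Set $k:=\lceil\theta^2\rceil$ and $c_0:=\frac12\EE[u_0]>0$. By Hoeffding's inequality, with probability at least $1-\ell e^{-ck}\to1$, the sum of $u_x$ over any $k$ consecutive vertices of $B$ is at least $c_0k$. Assume this, and suppose that $\lambda(B)>2-\delta_0$. Lemma~\ref{lem:sprinkle} with $m'\equiv1$ and $n=n_0$, together with \eqref{eq:catalan}, gives $\sum_xu_x\pi_x\le2\delta_0$.

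Cut $\Gamma$ whenever it is at distance $k$ from the previous cutting point. Each piece except for the last one visits $k$ consecutive vertices after its start. Hence $\E[Q]\le1+2\delta_0n_0/(c_0k)$. Each piece stays in an interval with at most $2k+1$ vertices, for which $\lambda\le2-1/k$ by \eqref{eq:catalan}. Lemma~\ref{lem:cut} now yields
\[
\frac1k\le\delta_0+C\theta^2\sqrt{\delta_0/k}\le C\theta^{-5/2}.
\]
This is a contradiction for large $N$.
\end{proof}

\begin{lemma}\label{lem:local}
With $\PP$-probability tending to one, the following holds whenever $I$ is an interval or $G_N$, and $y\ge2-\delta_0/2$. If $\lambda(I')\le y$ for all intervals $I'\subseteq I$ with $|I'|\le2L+1$, then $\lambda(I)\le y+\zeta$.
\end{lemma}

\begin{proof}
Every interval with $L$ vertices contains at least $\log N-3$ blocks. By Lemma~\ref{lem:fast}, independence and a union bound, with probability tending to one each such interval contains a fast block. We assume this and take $n=N^2$.

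Cut $\Gamma$ whenever it is at distance $L$ in $I$ from the previous cutting point, and let $Q_0$ be the number of cuts. Every piece stays in an interval with at most $2L+1$ vertices. Each of the first $Q_0$ pieces crosses a fast block, so it contains a walk of at least $\ell-1$ steps inside this block. We separate these walks by further cuts, which leaves at most $3Q_0+1$ pieces. With $\nu:=\E[Q_0]/n$, Lemma~\ref{lem:cut} gives
\[
\lambda(I)\le y-\tfrac12\delta_0(\ell-1)\nu+C\log N\sqrt{3\nu+N^{-2}} .
\]
Maximizing over $\nu\ge0$, we get $\lambda(I)\le y+C\log^2N/(\delta_0\ell)\le y+\zeta$.
\end{proof}

\subsection{The distribution of small currents}

Let $W$ be an interval with $H:=3L+1$ vertices, and define
\[
F(y):=\PP(\lambda(W)\ge y).
\]
We write $u_x=\psi(\xi_x)$, where the $\xi_x$ are independent standard exponential variables and $\psi$ is decreasing. By \eqref{eq:density}, the density of $u_x$ is comparable to $u^\kappa$ on $(0,1-1/b)$. Hence $\psi$ is Lipschitz, and for almost all $\xi>0$,
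\begin{equation}\label{eq:psi}
c\psi(\xi)\le-\psi'(\xi)\le C\psi(\xi)\qquad\text{and}\qquad ce^{-\xi/(1+\kappa)}\le\psi(\xi)\le Ce^{-\xi/(1+\kappa)}.
\end{equation}
We regard $\lambda(W)$ as an increasing function $\Lambda(\xi)$ of the vector $\xi=(\xi_x)_{x\in W}$. Set
\[
k_1:=\Big\lfloor\frac{\log N}{3(1+\kappa)\theta}\Big\rfloor,\qquad\delta_1:=\frac5{k_1},\qquad g:=\frac{1}{\sqrt H\log^{A+5}N},\qquad\bar g:=\frac{\theta^4}{\log^2N}.
\]
Our choices ensure that
\begin{equation}\label{eq:scales}
\zeta\ll g\ll\bar g\ll\delta_1\ll\delta_0 .
\end{equation}
The probability that $k_1$ given consecutive vertices all have $u_x\le1/k_1$ is at least $(ck_1^{-1-\kappa})^{k_1}\ge N^{-1/2}$. In that case, $\lambda(W)\ge(1-1/k_1)(2-3/k_1)$ by \eqref{eq:catalan}. Therefore
\begin{equation}\label{eq:island}
F(2-\delta_1)\ge N^{-1/2}.
\end{equation}
The next two lemmas say that near $2$, the function $F$ hardly changes over a distance $g$, but changes by a large factor over a distance $\bar g$.

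\begin{lemma}\label{lem:wegner}
For all $y\ge2-2\delta_1$, we have $F(y+2g)\ge(1-2/\log N)F(y)-N^{-4}$.
\end{lemma}

\begin{proof}
Set $s:=\log^{-A}N$ and $k:=\lfloor k_1/10\rfloor$, so that $y\ge2-1/k$. Call a vertex $x$ marked if $s\le\xi_x\le\log(1/s)$. Let $\cB$ be the set of all $\xi$ for which $\Lambda(\xi)\ge y$, any $k$ consecutive vertices of $W$ contain a marked one, and $\sum_x\xi_x\le H+\sqrt H\log N$. The second condition fails with probability at most $H(2s)^k\le N^{-5}$. The third fails with probability at most $\exp(-c\log^2N)$. Thus $\PP(\xi\in\cB)\ge F(y)-N^{-4}$.

Fix $\xi\in\cB$, take $n=n_0$, and let $\pi_*$ be the sum of $\pi_x$ over the marked vertices. Cut $\Gamma$ at each visit to a marked vertex. Then $\E[Q]\le1+n_0\pi_*$. Every piece stays in an interval with at most $k+1$ vertices, for which $\lambda\le2-2/k$. Lemma~\ref{lem:cut} gives $1/k\le C\theta^2\sqrt{\pi_*+1/n_0}$, and so
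\[
\pi_*\ge c\,\theta^{-2}\log^{-2}N .
\]
Now multiply $\xi$ by $1+t$, where $t:=H^{-1/2}\log^{-2}N$. No $m_x$ decreases. By \eqref{eq:psi}, at a marked vertex $m_x$ increases by at least $ct\xi_xe^{-\xi_x}\ge cts$. Lemma~\ref{lem:sprinkle} shows that
\[
\Lambda((1+t)\xi)\ge y+cts\pi_*-n_0^{-1/3}\ge y+2g .
\]
A change of variables then gives
\begin{align*}
F(y+2g)\ge\PP(\xi\in(1+t)\cB)&=\EE\Big[\mathbf 1_{\{\xi\in\cB\}}(1+t)^He^{-t\sum_x\xi_x}\Big]\\
&\ge e^{-t^2H/2-t\sqrt H\log N}\,\PP(\xi\in\cB).
\end{align*}
The exponential factor is at least $1-2/\log N$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\beta:=1+\theta/\log N$. For all $y\ge2-\delta_1$, we have $F(y-\bar g)\ge F(y)^{1/\beta}$.
\end{lemma}

\begin{proof}
We first show that every increasing set $\cB$ satisfies
\begin{equation}\label{eq:power}
\PP(\xi/\beta\in\cB)\le\PP(\xi\in\cB)^\beta .
\end{equation}
This is a continuous form of a classical inequality for increasing events; see Theorem~2.38 in \cite{Gri}. For a single coordinate and an increasing function $\phi\ge0$, we have $\EE[\phi(\xi_x/\beta)^\beta]^{1/\beta}\le\EE[\phi(\xi_x)]$. Indeed, equality holds for indicators of half-lines, and the general case follows from Minkowski's inequality. Applying this to the conditional probability of $\cB$ given one coordinate, we get \eqref{eq:power} by induction on the number of coordinates.

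It remains to show that $\Lambda(\xi)\ge y$ implies $\Lambda(\xi/\beta)\ge y-\bar g$. Write $u'_x:=\psi(\xi_x/\beta)$. By \eqref{eq:psi}, we have $u_x'-u_x\le C(\beta-1)\xi_xu_x'$. If $\xi_x\le4(1+\kappa)\theta$, then $\xi_xu'_x\le C\theta u_x$. Otherwise, $\xi_xu'_x\le C/\log N\le C\delta_1$. In both cases,
\[
u_x'\le(1+\sigma)u_x+\sigma\delta_1,\qquad\text{where }\sigma:=C\theta^2/\log N .
\]
Set $m'':=1-(1+\sigma)u>0$. Then $m=(m''+\sigma)/(1+\sigma)$, so convexity and \eqref{eq:catalan} give
\[
\lambda(W,m'')\ge(1+\sigma)y-2\sigma\ge y-\sigma\delta_1 .
\]
Moreover, $m''\le1-u'+\sigma\delta_1$, and $\lambda$ is subadditive in $m$. Hence $\lambda(W,m'')\le\Lambda(\xi/\beta)+2\sigma\delta_1$. Since $3\sigma\delta_1\le\bar g$, the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:env}}

We call the intervals with $H$ vertices which start at a multiple of $L$ \textbf{windows}. On the segment, a window which would extend beyond $N$ is replaced by $[N-3L,N]$. The number of windows is $M\sim N/L$, and every interval with at most $2L+1$ vertices is contained in a window. Define
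\[
y_-:=\sup\{y\colon F(y)\ge\theta/M\}\qquad\text{and}\qquad y_+:=\sup\{y\colon F(y)\ge1/(\theta M)\}.
\]
As $F$ is left-continuous, both suprema are attained. By \eqref{eq:catalan} and \eqref{eq:island}, we have $2-\delta_1\le y_-\le y_+\le2$. Below, ``with high probability'' means with $\PP$-probability tending to one. We work on the event of Lemma~\ref{lem:local}. Then all values of $\lambda$ lie in $[1/b,3]$, so by \eqref{eq:lambdaJ}, differences of $\lambda$ and of $J$ are comparable.

We start with (a). Lemma~\ref{lem:wegner} at $y_--g$ gives $F(y_--g)\le2\theta/M$. Applying the lemma again, we see that for all $y\ge y_-$,
\[
\PP(y-g\le\lambda(W)\le y)\le F(y-g)-F(y+g)\le\frac{5\theta}{M\log N}.
\]
Hence the expected number of pairs of disjoint windows $W,W'$ with $\lambda(W)\ge y_-$ and $\lambda(W)-g\le\lambda(W')\le\lambda(W)$ is at most $10\theta^2/\log N$, which tends to zero.

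Let $W_*$ be a window with the largest value of $\lambda$, and call this value $\lambda_*$. There are at least $M/5$ disjoint windows, so $\lambda_*\ge y_-$ with probability at least $1-e^{-\theta/5}$. Thus, with high probability, every window disjoint from $W_*$ has $\lambda\le\lambda_*-g$. Only boundedly many windows are within distance $2H$ of $\{0,N\}$, and $F(y_-)\to0$. So with high probability, $W_*$ is not one of them.

Let $[p,q]$ consist of all vertices within distance $H$ of $W_*$, and let $K$ be an interval without a vertex in $(p,q)$. Every window which intersects $K$ is disjoint from $W_*$. By Lemma~\ref{lem:local} and \eqref{eq:scales},
\[
\lambda(K)\le\lambda_*-g+\zeta\le\lambda([p,q])-g/2 .
\]
This proves (a) for a sufficiently large $C_0$.

For (b), note that $\lambda(G_N)\ge\lambda_*\ge2-\delta_1$, so that $J_N\le\frac13$. A union bound gives $\PP(\lambda_*>y_+)\le1/\theta$. By Lemma~\ref{lem:local}, we thus have $\lambda(G_N)\le y_++\zeta$ with high probability. On the other hand, Lemma~\ref{lem:growth} gives
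\[
MF(y_+-\bar g)\ge M(\theta M)^{-1/\beta}=\log^{1-o(1)}N\to\infty .
\]
Each of the two ranges in (b) contains at least $M/30$ disjoint windows. With high probability, each of them therefore contains a window $W_i$ with $\lambda(W_i)\ge y_+-\bar g\ge\lambda(G_N)-2\bar g$. This proves (b).

For (c), Lemma~\ref{lem:fast} and Markov's inequality show that with high probability, all but $o(N/\ell)$ blocks are fast. A fast block $B$ satisfies $\lambda(B)\le\lambda(G_N)-\delta_0/2$, and hence $J(B)\ge J_N+\theta^{-8}$. \qed

\section{Lower bounds on the mixing times}\label{sec:lower}

We fix rates which satisfy (b) and (c) of Proposition~\ref{pro:env}, and choose vertices $z_1\in W_1$ and $z_2\in W_2$. Staying close to either vertex is almost optimal. We show that moving from one to the other is expensive.

\begin{lemma}\label{lem:transit}
On $\cG$, for all $t\le N\log^2N$, both $D_{0,t}(z_1,z_2)$ and $D_{0,t}(z_2,z_1)$ are at least $2J_Nt+\frac16\theta^{-8}N$.
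\end{lemma}

\begin{proof}
A path between $z_1$ and $z_2$ traverses one of the two ranges in (c). It therefore contains $k:=\lceil N/(10\ell)\rceil$ successive pieces, each of which crosses an interval $B$ as in (c) while staying inside it. Consider such a piece, and let $u$ be its duration. If $u\le\ell$, its cost is at least $\ell-1\ge2J_Nu+\ell/4$, since $J_N\le\frac13$. If $u>\ell$, we apply \eqref{eq:means} and \eqref{eq:good} to $B$. In both cases, the cost is at least $2J_Nu+2\theta^{-8}\ell-\chi(u)$. Each of the $k+1$ remaining pieces has cost at least $2J_Nu-\chi(u)$, where $u$ is again its duration. By the Cauchy--Schwarz inequality, the error terms add up to at most
\[
\sqrt{(2k+1)(t+2k+1)}\,\log^2N\le C\ell^{-1/2}N\log^3N=o(\theta^{-8}N).
\]
As $2k\theta^{-8}\ell\ge\frac15\theta^{-8}N$, the claim follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:order}]
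Set $t:=\theta^{-14}N\log^2N$. By (b), \eqref{eq:means} and \eqref{eq:good}, on $\cG$ we have for $i\in\{1,2\}$
\[
D_{0,t}(z_i,z_i)\le2J(W_i)t+2|W_i|+\chi(t)\le2J_Nt+3\theta^{-9}N .
\]
We combine this with Lemmas~\ref{lem:variational} and~\ref{lem:transit}. On $\cG$, the process started from $\rho(z_1,\cdot)$ satisfies $h_t(z_1)<h_t(z_2)$, while the process started from $\rho(z_2,\cdot)$ satisfies $h_t(z_1)>h_t(z_2)$. By \eqref{eq:height}, these are disjoint events for the particle configuration. Since $\P(\cG)\to1$, one of the two laws at time $t$ is at total variation distance at least $\frac12-o(1)$ from the stationary distribution. Hence $\tmix(\varepsilon)\ge t$ for every $\varepsilon<\frac12$ and all large $N$.
\end{proof}

\end{document}
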